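\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp smooth rigidity in codimension one]{Sharp smooth rigidity for conservative and dissipative codimension one Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
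We determine which codimension one Anosov flows in dimension at least four are smoothly rigid. A continuous conjugacy between two such flows is a $C^\infty$ diffeomorphism, unless both are constant roof suspensions or both have a $C^\infty$ one-dimensional stable distribution. No flow of either exceptional kind is rigid, and the second kind includes flows which are not suspensions. For a pair of volume preserving flows only the first exception remains. Gogolev and Rodriguez Hertz had obtained $C^1$ regularity for an open and dense set of volume preserving flows. The proof extracts $C^\infty$ matching functions from the asymptotics of temporal distances at periodic points.
\end{abstract}
\maketitle

\section{Introduction}

All manifolds in this paper are closed and connected, and all Anosov flows are $C^\infty$. A flow $\phi^t\colon M\to M$ with generator $X$ is {\it Anosov} if it preserves a splitting $TM=E^s\oplus\R X\oplus E^u$, contracts $E^s$ exponentially and expands $E^u$ exponentially. It has {\it codimension one} if $\dim E^s=1$. The case $\dim E^u=1$ reduces to this one by reversing time. For a long time the only known examples in dimension at least four were suspensions. Recently Fenley, Mann and Potrie~\cite{FMP} found others, disproving the Verjovsky conjecture.

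A {\it conjugacy} between $\phi_1^t\colon M_1\to M_1$ and $\phi_2^t\colon M_2\to M_2$ is a homeomorphism $h$ with $h\circ\phi_1^t=\phi_2^t\circ h$ for all $t$. For Anosov flows $h$ and $h^{-1}$ are H\"older continuous, and for constant roof suspensions they are usually no better. The rigidity problem asks when $h$ has to be smooth.

For contact flows this problem was studied by Feldman and Ornstein~\cite{FO} in dimension three and, under bunching assumptions, by Hamenst\"adt~\cite{Ham} and by Gogolev and Rodriguez Hertz~\cite{GRH4} in higher dimension. In dimension three, a conjugacy of volume preserving flows is smooth unless they are constant roof suspensions~\cite{GRH2}. Gogolev, Leguil and Rodriguez Hertz~\cite{GLRH} proved that a conjugacy of transitive dissipative 3-dimensional flows is smooth unless it swaps the SRB measures or one of the strong foliations is $C^1$.

For codimension one flows in dimension at least four, the strongest results known to us are those of Gogolev and Rodriguez Hertz~\cite{GRH1}, in which both flows preserve volume. They prove that $h$ is $C^1$ if $\phi_1^t$ lies in a certain open and dense set. They also prove that $h$ is $C^\infty$ if $\dim M_1=4$, some periodic orbit has non-real multipliers, and the flows are not constant roof suspensions. Our first theorem contains both results.

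\begin{theorem}\label{thm_vol}
Let $h$ be a conjugacy between volume preserving codimension one Anosov flows $\phi_i^t\colon M_i\to M_i$, $i=1,2$, where $\dim M_i\ge4$. Then $h$ is a $C^\infty$ diffeomorphism or both flows are constant roof suspensions.
\end{theorem}

Without invariant volumes there is exactly one more exception.

\begin{theorem}\label{thm_main}
Let $h$ be a conjugacy between codimension one Anosov flows $\phi_i^t\colon M_i\to M_i$, $i=1,2$, where $\dim M_i\ge4$. Then one or more of the following is true:
\begin{enumerate}
\item both flows are constant roof suspensions;
\item both stable distributions $E^s_1$ and $E^s_2$ are $C^\infty$;
\item $h$ is a $C^\infty$ diffeomorphism.
\end{enumerate}
If (1) fails, then $h$ restricts to a $C^\infty$ diffeomorphism on every weak unstable leaf.
\end{theorem}

This list cannot be shortened.

\begin{theorem}\label{thm_sharp}
\leavevmode
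\begin{enumerate}
\item Suppose that a codimension one Anosov flow $\phi^t$ is a constant roof suspension or has a $C^\infty$ stable distribution. Then arbitrarily $C^\infty$ close to $\phi^t$ there are Anosov flows which are conjugate, but not $C^1$ conjugate, to $\phi^t$.
\item There is a volume preserving codimension one Anosov flow on a $4$-manifold which has a $C^\infty$ stable distribution and is not a suspension.
\end{enumerate}
\end{theorem}

\begin{remark}
Call $\phi^t$ {\it rigid} if every conjugacy from $\phi^t$ to an Anosov flow is a $C^\infty$ diffeomorphism. By Theorems~\ref{thm_main} and~\ref{thm_sharp}, a codimension one Anosov flow in dimension at least four is rigid if and only if it is not a constant roof suspension and $E^s$ is not $C^\infty$. Theorem~\ref{thm_sharp} also shows that Theorem~\ref{thm_vol} becomes false if only one of the flows is assumed to preserve volume.
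\end{remark}

\begin{remark}
The flow in Theorem~\ref{thm_sharp}(2) is the topological flow of~\cite{FMP} equipped with a suitable atlas. No other result of this paper depends on that preprint. We do not know whether $E^s$ can be $C^\infty$ for a suspension, in dimension at least four, whose roof is not cohomologous to a constant.
\end{remark}

As in~\cite{FO, GRH1}, we solve for the conjugacy using temporal distances as matching functions. In our setting these are a priori only H\"older. We show that they belong to the Sobolev space $W^{1,1}$. Next we show that their differentials have full rank at a dense set of periodic points, unless the flow is a constant roof suspension. This replaces the genericity assumption of~\cite{GRH1}. At such a periodic point we split off the slowly decaying part of each temporal distance. These parts are $C^\infty$ and still match, which gives smoothness along unstable leaves. Finally, a mismatch of stable multipliers turns out to force smoothness of $E^s$.

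Several of the ideas have precedents. Higher dimension enters through the estimate~\eqref{eq_kappa}, as it does in~\cite{Gh, GRH1}. The functions $g_v$ of Section~\ref{sec_caseII} are versions of the templates of Tsujii and Zhang~\cite{TZ}. An alternative between recovering multipliers and extra regularity of a strong distribution appears, in dimension three, in~\cite{GLRH}. Lemma~\ref{lem_uniform} is a relative of de la Llave's bootstrap~\cite{dlL} and of the source estimates of~\cite{GBL}.

We end with an application to diffeomorphisms. In~\cite[Theorem~1.7]{GRH3}, matching of Jacobians is shown to give a $C^{1+\eps}$ conjugacy for generic diffeomorphisms near a generic codimension one automorphism which satisfies a pinching condition. The following global statement needs none of these assumptions. Its two-dimensional counterpart is proved in~\cite{GLRH}, also by suspending with the Jacobian.

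\begin{corollary}\label{cor_diffeo}
Let $f_1,f_2$ be $C^\infty$ Anosov diffeomorphisms with one-dimensional stable bundles on manifolds of dimension at least $3$, and let $h$ be a homeomorphism with $h\circ f_1=f_2\circ h$. Suppose that $|\det Df_1^n(p)|=|\det Df_2^n(h(p))|$ whenever $f_1^n(p)=p$, and that these numbers are not all equal to $1$. Then $h$ is a $C^\infty$ diffeomorphism.
\end{corollary}

\subsection{Organization}
Section~2 collects standard facts, studies the regularity of temporal distances and constructs the smooth matching functions. Section~3 proves smoothness along unstable leaves and deduces Theorem~\ref{thm_vol} and Corollary~\ref{cor_diffeo}. Theorems~\ref{thm_main} and~\ref{thm_sharp} are proved in Sections~4 and~5.

\section{Preliminaries}

\subsection{Invariant foliations and measures}

Let $\phi^t\colon M\to M$ be an Anosov flow with $\dim E^s=1$ and $d=\dim E^u\ge2$. We write $W^s,W^u$ for the strong foliations and $W^{0s},W^{0u}$ for the weak ones. Leafwise distances are $d^s,d^u$, and $W^s_\delta(x),W^u_\delta(x)$ are closed leafwise balls. The stable and unstable Jacobians are $J^s\phi^t$ and $J^u\phi^t$. If $\phi^T(p)=p$, we call $J^s\phi^T(p)$ the {\it stable multiplier}. All $d\ge2$ singular values of $D\phi^t|_{E^u}$ grow exponentially, so there is $\kappa>0$ with
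\begin{equation}\label{eq_kappa}
\|D\phi^t|_{E^u(x)}\|\le Ce^{-\kappa t}J^u\phi^t(x),\qquad t\ge0 .
\end{equation}
A map is {\it uniformly smooth} along a foliation if its leafwise derivatives of all orders exist and are continuous on $M$. We use the following classical facts. See~\cite{KH} for the general theory and for the Livshits theorem.

\begin{enumerate}
\item[(A1)] The flow is transitive~\cite{V}, so its weak foliations are minimal. It is a constant roof suspension if and only if $W^s$ and $W^u$ are jointly integrable. If it is not, then $W^s$ is minimal. See~\cite[Theorem~1.8 and Section~3]{Pl} and~\cite[Section~3.1]{GRH1}.

\item[(A2)] Local leaves are $C^\infty$ and vary continuously in the $C^\infty$ topology. The bundle $E^s$ is H\"older, and is uniformly smooth along $W^{0s}$. Local holonomies of $W^{0s}$ are absolutely continuous with bounded Jacobians. The codimension one bundle $E^{0u}=TW^{0u}$ is $C^1$; see~\cite{HPS,Hass}.

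\item[(A3)] ({\it Distortion.}) Integrals of a H\"older function over two orbit segments which stay close differ by a uniformly bounded amount. ({\it Specification}~\cite{B}.) For every $\eps>0$ there is $T_\eps$ with the following property. For all $x$ and $T>0$ there is a point $p=\phi^{T'}(p)$ with $T\le T'\le T+T_\eps$, whose orbit is $\eps$-dense and satisfies $\dist(\phi^tp,\phi^tx)<\eps$ for $0\le t\le T$.

\item[(A4)] Suppose that $W^s$ is minimal and oriented, and let $\beta$ be the topological entropy. The Margulis measures define a continuous flow $\eta^s$ whose orbits are the leaves of $W^s$, and $\phi^t\circ\eta^s=\eta^{se^{-\beta t}}\circ\phi^t$. If one stable arc is obtained from another by sliding along strong unstable leaves, then the two arcs have the same $\eta$-length. See~\cite{Mar} and~\cite[Section~20.5]{KH}.

\item[(A5)] Let $\mu$ be the SRB measure. Its entropy is $\beta_0=\int\log J^u\phi^1\,d\mu>0$. Lebesgue almost every point of $M$ is forward generic for $\mu$, and by (A2) so is almost every point of each unstable leaf. The potential $\frac d{dt}\big|_{t=0}\log J^s\phi^t$ has zero pressure. Two H\"older potentials with the same equilibrium state are cohomologous up to a constant. See~\cite{BR,KH}.

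\item[(A6)] If a conjugacy $h$ between two such flows preserves all stable multipliers, then $h$ and $h^{-1}$ are uniformly smooth along the one-dimensional stable foliations (de la Llave~\cite{dlL}, as used in~\cite{GRH1}). A map which is uniformly smooth along $W^s$ and $W^{0u}$, or along $W^{0s}$ and $W^u$, is $C^\infty$ (Journ\'e~\cite{J}).
\end{enumerate}

By (A1), being a constant roof suspension is unaffected by conjugacies and by finite covers. A conjugacy lifts to the covers which orient the stable foliations, and smoothness is a local property. So in the proofs of Theorems~\ref{thm_vol} and~\ref{thm_main} we assume that the stable foliations are oriented. Until the end of Section~4 we fix $\phi_1^t$, $\phi_2^t$ and $h$ as in Theorem~\ref{thm_main}. Objects without an index refer to $\phi^t=\phi_1^t$.

On a closed Euclidean ball $B$, let $\|g\|_k$ be the largest of the sup norms of $g,Dg,\dots,D^kg$. For $0<\alpha<1$, let $\|g\|_\alpha$ be the H\"older norm. We need the interpolation inequality~\cite[Theorem~A.5]{Ho}
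\begin{equation}\label{eq_interp}
\|g\|_j\le C\|g\|_\alpha^{\frac{k-j}{k-\alpha}}\|g\|_k^{\frac{j-\alpha}{k-\alpha}},\qquad 0\le\alpha<1\le j\le k .
\end{equation}
Also, if $f\colon B\to B$ is smooth and $\|Df\|\le\frac12$, then the chain rule gives
\begin{equation}\label{eq_LY}
\|g\circ f\|_k\le2^{-k}\|g\|_k+C\|g\|_{k-1},
\end{equation}
where $C$ depends only on $k$ and $\|f\|_k$.

\subsection{Regularity of temporal distances}

For $y\in W^s(x)$, let $\Hol_{x,y}$ be the holonomy along $W^s$ from a neighborhood of $x$ in $W^{0u}(x)$ to a neighborhood of $y$ in $W^{0u}(y)$. For $z\in W^u(x)$ near $x$ write
$$
\Hol_{x,y}(z)=\phi^{\rho_{x,y}(z)}(H_{x,y}(z)),\qquad H_{x,y}(z)\in W^u_{loc}(y),\qquad\rho_{x,y}(x)=0 .
$$
The function $\rho_{x,y}$ is the {\it temporal distance}, called a simple periodic cycle functional in~\cite{GRH1}. As long as $d^s(x,y)$ is bounded, $\rho_{x,y}$ and $H_{x,y}$ are defined on balls of uniform size and are continuous in all variables. All temporal distances vanish exactly when $W^s$ and $W^u$ are jointly integrable. The definition gives the identities
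\begin{align}
\rho_{x,y}&=\rho_{\phi^tx,\phi^ty}\circ\phi^t,\label{eq_P1}\\
\rho_{x,y'}&=\rho_{x,y}+\rho_{y,y'}\circ H_{x,y}, && y'\in W^s(x),\label{eq_P2}\\
\rho_{z,\Hol_{x,y}(z)}&=\rho_{x,y}-\rho_{x,y}(z), && z\in W^u_{loc}(x),\label{eq_P3}
\end{align}
and the matching relation
\begin{equation}\label{eq_match}
\rho^1_{x,y}=\rho^2_{h(x),h(y)}\circ h .
\end{equation}

Fix numbers $a,b$ with $\max(0,\beta_0-\kappa)<a<b<\beta_0$, and consider the three multiplicative cocycles
\begin{equation}\label{eq_good}
e^{-(a+\kappa)t}J^u\phi_1^t(x),\qquad e^{bt}J^s\phi_1^t(x),\qquad e^{bt}J^s\phi_2^t(h(x)).
\end{equation}
We call $x$ {\it good} if all three tend to $0$ as $t\to+\infty$. Let $G_K$ be the set of good points at which all three are at most $K$ for all $t\ge0$. Every good point lies in some $G_K$. By~\eqref{eq_kappa}, we have $\|D\phi^t|_{E^u(x)}\|\le CKe^{at}$ on $G_K$.

{\it Almost every point of each unstable leaf is good.} Indeed, $\mu$ and $h_*\mu$ both have entropy $\beta_0$. Since the stable potentials have zero pressure, the stable exponents of both measures are at most $-\beta_0<-b$. Also $\beta_0<a+\kappa$. So every forward generic point of $\mu$ is good.

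\begin{lemma}\label{lem_reg}
There is $\delta_0>0$ with the following property. For $y\in W^s_{\delta_0}(x)$ there is a smooth function $q_{x,y}$ on $U=W^u_{\delta_0}(x)$, bounded in each $C^k$ norm uniformly in $x$ and $y$, such that:
\begin{enumerate}
\item $|\rho_{x,y}-q_{x,y}|\le Cd^s(x,y)$ on $U$;
\item $\rho_{x,y}$ is differentiable at each $z\in U\cap G_K$, with a remainder estimate which depends only on $K$, and $\|D\rho_{x,y}(z)-Dq_{x,y}(z)\|\le C_Kd^s(x,y)$;
\item $\rho_{x,y}\in W^{1,1}(U)$, and its weak and pointwise derivatives agree almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
We work on a ball slightly larger than $U$. Put $\bar z=\Hol_{x,y}(z)$ and $\eps_n=d^s(\phi^nz,\phi^n\bar z)$. Since $W^{0u}$ is $C^1$, we have $\eps_0\le Cd^s(x,y)$. Hence $\eps_n\le Cd^s(x,y)J^s\phi^n(z)$.

Fix a smooth vector field $N$ transverse to $E^{0u}$. Let $P$ and $\bar P$ be the weak unstable plaques through $\phi^nz$ and $\phi^n\bar z$, and let $\pi_n\colon P\to\bar P$ be the holonomy along the orbits of $N$. Let $\tau$ be the function on $W^{0u}_{loc}(y)$ which equals $t$ on $\phi^t(W^u_{loc}(y))$. The function $\tau_n=\tau\circ\phi^{-n}$ on $\bar P$ is constant on unstable plaques and satisfies $X\tau_n=1$. So its derivatives are bounded independently of $n$. Define
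$$
F_n(z)=\tau_n(\pi_n(\phi^nz)),\qquad q_{x,y}=F_0,\qquad\Delta_n=F_{n+1}-F_n .
$$
The function $F_n$ is smooth, and its $C^k$ norm is bounded in terms of $n$ and $k$. Since $\rho_{x,y}(z)=\tau_n(\phi^n\bar z)$, we have $|F_n(z)-\rho_{x,y}(z)|\le C\eps_n$. This proves (1) and shows that $\rho_{x,y}=q_{x,y}+\sum_{n\ge0}\Delta_n$.

Now $F_{n+1}=\tau_n\circ\pi_n'\circ\phi^n$, where $\pi_n'\colon P\to\bar P$ is the holonomy along the vector field $(\phi^{-1})_*N$. Work in a chart around $\phi^nz$. The point $\pi_n(\phi^nz)$ is reached by flowing along $N$ for time $O(\eps_n)$. So for a unit vector $v$ tangent to $P$ at $\phi^nz$ we have $D\pi_n(v)=v+cN+O(\eps_n)$ for some number $c$. This vector is tangent to $\bar P$ and $E^{0u}$ is Lipschitz, so $c=O(\eps_n)$. The same holds for $\pi_n'$. Thus the 1-jets of $\pi_n$ and $\pi_n'$ at $\phi^nz$ differ by $O(\eps_n)$. Together with~\eqref{eq_kappa} this gives
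\begin{equation}\label{eq_Delta}
\begin{aligned}
|\Delta_n(z)|&\le Cd^s(x,y)J^s\phi^n(z),\\
\|D\Delta_n(z)\|&\le Cd^s(x,y)\,e^{-\kappa n}J^s\phi^n(z)J^u\phi^n(z).
\end{aligned}
\end{equation}

Let $z\in G_K$. Then $\|D\Delta_n(z)\|\le CK^2d^s(x,y)e^{-(b-a)n}$. So the series $\ell=Dq_{x,y}(z)+\sum D\Delta_n(z)$ converges, and $\|\ell-Dq_{x,y}(z)\|\le C_Kd^s(x,y)$. Given a small $r>0$, let $n_r$ be the largest integer with $Kre^{an_r}\le c_0$, where $c_0$ is a small constant. By induction, using~\eqref{eq_kappa} and (A3), the sets $\phi^n(W^u_r(z))$ have small diameter for $n\le n_r$. Hence on $W^u_r(z)$ we have
$$
\|D\Delta_n\|\le C_Ke^{-(b-a)n}\quad(n\le n_r),\qquad\sum_{n>n_r}|\Delta_n|\le C_Ke^{-bn_r}\le C_K'r^{b/a}.
$$
Therefore, in a chart, for $z'\in W^u_r(z)$,
\begin{multline*}
r^{-1}|\rho_{x,y}(z')-\rho_{x,y}(z)-\ell(z'-z)|\\
\le Cr+\sum_{n\ge0}\min\big(C_nr,\,C_Ke^{-(b-a)n}\big)+C_Kr^{b/a-1}.
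\end{multline*}
The right side tends to $0$ with $r$. This proves (2).

For (3), note that $J^s\phi^nJ^u\phi^n$ is comparable to the full Jacobian $\Jac\phi^n$. Foliate a neighborhood of $U$ in $M$ smoothly by discs $U'$ transverse to $W^{0s}$, so that weak stable holonomy maps $U$ into each of them. By (A2) and (A3), $\int_U\Jac\phi^n\le C\int_{U'}\Jac\phi^n$. Averaging over the discs gives
$$
\int_U\Jac\phi^n\le C\int_M\Jac\phi^n=C\operatorname{vol}(M).
$$
By~\eqref{eq_Delta}, $\|D\Delta_n\|_{L^1(U)}\le Ce^{-\kappa n}$. So $\sum\Delta_n$ converges in $W^{1,1}(U)$. The weak derivative is given by the same series as $\ell$, and almost every point is good.
\end{proof}

By~\eqref{eq_P1}, the differentiability statement in (2) and the statement (3) hold near $x$ for every $y\in W^s(x)$, uniformly when $d^s(x,y)$ is bounded. Since difference quotients converge uniformly, $D\rho_{x,\eta^sx}(x)$ is continuous in $(x,s)\in G_K\times\R$.

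From now until the end of Section~4 we assume that the flows are not constant roof suspensions, so that $\eta^s$ is defined. For a good point $x$ put
$$
\cD(x)=\operatorname{span}\{D\rho_{x,y}(x):y\in W^s(x)\}\subset E^u(x)^*,\qquad m=\max_{x\text{ good}}\dim\cD(x).
$$
The function $\dim\cD$ is flow invariant, and it is lower semicontinuous on each $G_K$.

\begin{lemma}\label{lem_per}
Good periodic points $p$ with $\dim\cD(p)=m$ are dense in $M$. For each such $p$ there are $y_1,\dots,y_m\in W^s(p)$, as close to $p$ as we wish, such that the covectors $D\rho_{p,y_j}(p)$ form a basis of $\cD(p)$.
\end{lemma}

\begin{proof}
Take a good point $x$ with $\dim\cD(x)=m$, and let $c_t$ be any of the cocycles~\eqref{eq_good}. Given a small $\eps$ and a large $T$, take $p$ and $T'$ from (A3). Then $c_t(p)\le Cc_t(x)$ for $t\le T$, with $C$ independent of $\eps$. For $T\le t\le T'$ we have $c_t(p)\le C_\eps c_T(x)$, which is less than $1$ once $T$ is large. Hence $p$ is good, and $x,p\in G_K$ with $K$ independent of $\eps$. For small $\eps$, semicontinuity gives $\dim\cD(p)=m$. As the orbit of $p$ is $\eps$-dense, the first assertion follows.

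For the second, start with any basis of this form. Move the points $y_j$ forward by a large multiple of the period and use~\eqref{eq_P1}.
\end{proof}

\subsection{Smooth matching functions}

Fix $\nu\in(0,1)$. Call a sequence $(x_n)_{n\ge0}$ {\it slow} if it satisfies a linear recurrence with constant coefficients whose characteristic roots all have modulus at least $\nu$. Slow sequences form a vector space, and
\begin{equation}\label{eq_slow}
\text{a slow sequence which is $o(\nu^n)$ vanishes identically.}
\end{equation}
Indeed, the solutions of such a recurrence which are $o(\nu^n)$ form a finite-dimensional shift invariant space, on which the shift can have no complex eigenvector.

Let $p$ be a periodic point, and identify $B=W^u_{\delta_0}(p)$ with a Euclidean ball by the exponential map of the leaf. Let $T$ be a multiple of the period, so large that $f=\phi^{-T}|_B$ satisfies $\|Df\|\le\frac12$. Put $\lambda=J^s\phi^T(p)$ and $Lg=g\circ f$.

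\begin{proposition}\label{prop_Q}
Suppose that $\lambda<\nu$. For each $y\in W^s_{\delta_0}(p)$ there is $Q_y\in C^\infty(B)$ such that:
\begin{enumerate}
\item for all $z\in B$ and $v\in E^u(z)$, the sequences $L^nQ_y(z)$ and $D(L^nQ_y)(z)v$ are slow;
\item $\|L^n(\rho_{p,y}-Q_y)\|_0=o(\nu^n)$;
\item $D\big(L^n(\rho_{p,y}-Q_y)\big)(z)=o(\nu^n)$ at every good point $z\in B$.
\end{enumerate}
Assertions (1) and (2) hold for $\phi_2^t$ as well.
\end{proposition}

\begin{proof}
Put $q_n=q_{p,\phi^{nT}y}$. By~\eqref{eq_P1} we have $L^n\rho_{p,y}=\rho_{p,\phi^{nT}y}$. So Lemma~\ref{lem_reg}(1), which holds for either flow, gives $\|L^n\rho_{p,y}-q_n\|_0\le C\lambda^n$. The functions $e_n=q_{n+1}-Lq_n$ are therefore $O(\lambda^n)$ in $C^0$, and they are bounded in every $C^k$. Fix $\lambda'\in(\lambda,\nu)$. By~\eqref{eq_interp}, $\|e_n\|_k\le C_k(\lambda')^n$ for every $k$.

By~\eqref{eq_LY}, compactness of the inclusion $C^k(B)\subset C^{k-1}(B)$ and Hennion's theorem~\cite{He}, the essential spectral radius of $L$ on $C^k(B)$ is at most $2^{-k}$. Take $k$ with $2^{-k}<\nu$. Then the spectral projection $\Pi$ for the part of the spectrum of modulus at least $\nu$ has finite rank. On $\ker\Pi$ the spectral radius of $L$ is less than $\nu$. Inverting $L$ on the range of $\Pi$, we define
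$$
Q_y=\Pi q_0+\sum_{j\ge0}L^{-1-j}\Pi e_j .
$$
The series converges because $\lambda'<\nu$. Its sum lies in the range of $\Pi$, which gives (1). Moreover,
$$
q_n-L^nQ_y=L^n(I-\Pi)q_0+\sum_{j<n}L^{n-1-j}(I-\Pi)e_j-\sum_{j\ge n}L^{n-1-j}\Pi e_j
$$
is $o(\nu^n)$ in $C^k$. Now (2) and (3) follow from Lemma~\ref{lem_reg}. Finally, by (1), (2) and~\eqref{eq_slow}, the function $Q_y$ does not depend on $k$. Hence it is $C^\infty$.
\end{proof}

At a good periodic point we always take $\nu=e^{-bT}$. This number exceeds the stable multipliers of both $p$ and $h(p)$. Also $\|Df(p)^{-n}\|=O(e^{anT})=O(\nu^{-n})$. So (3), applied at $z=p$, gives
\begin{equation}\label{eq_DQ}
DQ_y(p)=D\rho_{p,y}(p).
\end{equation}
Now apply the proposition to both flows, with the same $T$ and $\nu$. For $y$ and $z$ near $p$, the sequence $Q^1_y(\phi_1^{-nT}z)-Q^2_{h(y)}(\phi_2^{-nT}h(z))$ is slow. By (2) and~\eqref{eq_match} it is $o(\nu^n)$, so it vanishes. We obtain a matching relation between $C^\infty$ functions:
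\begin{equation}\label{eq_matchQ}
Q^1_y=Q^2_{h(y)}\circ h\quad\text{near $p$ in $W^u_1(p)$.}
\end{equation}

\subsection{Uniform bounds on derivatives}

The next lemma holds for any Anosov flow $\phi^t$.

\begin{lemma}\label{lem_uniform}
Let $\psi^t$ be a smooth flow on a closed manifold $Y$, and let $g\colon M\to Y$ be a H\"older map with $g\circ\phi^t=\psi^t\circ g$. Suppose that for a dense set of periodic points $p$ the restriction of $g$ to $W^u(p)$ is $C^\infty$ near $p$. Then $g$ is uniformly smooth along $W^u$ and $W^{0u}$.
\end{lemma}

\begin{proof}
Fix $t_0$ with $\|D\phi^{-t_0}|_{E^u}\|\le\frac14$. Let $g_x$ be the restriction of $g$ to $W^u_r(x)$, written in the exponential charts at $x$ and $g(x)$. For a small fixed $r$ we have
$$
g_x=\Psi_x\circ g_{\phi^{-t_0}x}\circ f_x ,
$$
where $\Psi_x$ and $f_x$ represent $\psi^{t_0}$ and $\phi^{-t_0}$. These maps are bounded in every $C^k$ uniformly in $x$, and $\|Df_x\|\le\frac12$. Let $\Lambda$ bound $\|D\Psi_x\|$, and take any $k\ge2$ with $\Lambda2^{-k}\le\frac12$.

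Let $\gamma$ be the orbit of one of the given periodic points. By equivariance, $g$ is smooth on the whole leaf $W^{0u}(\gamma)$. So $A=\max(1,\sup_{x\in\gamma}\|g_x\|_k)$ is finite. If $\alpha\in(0,1)$ is a H\"older exponent of $g$, then~\eqref{eq_interp} gives $\|g_x\|_j\le CA^{(j-\alpha)/(k-\alpha)}$ for $1\le j\le k$ and $x\in\gamma$.

Differentiate the displayed equation $k$ times. The term containing $D^kg$ is at most $\Lambda2^{-k}A$. Every other term is bounded by a constant times a product $\|D^{j_1}g\|\cdots\|D^{j_l}g\|$, where $\sum j_i\le k$ and either $l\ge2$ or $j_1<k$. Such a product is at most $CA^{\theta}$, where $\theta=(k-2\alpha)/(k-\alpha)<1$. The derivatives of order less than $k$ obey the same bound. Hence $A\le\frac12A+CA^\theta$, with $C$ independent of $\gamma$.

Thus $\|g_x\|_k$ is uniformly bounded on a dense set of points $x$, for every $k$. By the Arzel\`a--Ascoli theorem and continuity of $g$, the map $g$ is uniformly smooth along $W^u$. Equivariance extends this to $W^{0u}$.
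\end{proof}

We also need a linear version of this estimate.

\begin{lemma}\label{lem_linear}
Let $g_n$ be smooth vector valued functions on a closed ball $B$, bounded in $C^0$, such that $g_{n+1}=P_n\cdot(g_n\circ f_n)+R_n$. Suppose that $P_n$, $R_n$ and $f_n\colon B\to B$ are bounded in every $C^k$, and that $\|Df_n\|\le\frac12$. Then the $g_n$ are bounded in every $C^k$.
\end{lemma}

\begin{proof}
Let $\Lambda=\sup_n\|P_n\|_0$. As in~\eqref{eq_LY}, $\|g_{n+1}\|_k\le\Lambda2^{-k}\|g_n\|_k+C\|g_n\|_{k-1}+C$. For large $k$, inequality~\eqref{eq_interp} turns this into $\|g_{n+1}\|_k\le\frac12\|g_n\|_k+C'$.
\end{proof}

\section{Proof of Theorem~\ref{thm_vol} on rigidity of volume preserving flows}

The theorem follows from the next proposition, which does not involve invariant volumes.

\begin{proposition}\label{prop_u}
If the flows are not constant roof suspensions, then $h$ and $h^{-1}$ are uniformly smooth along the weak unstable foliations.
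\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm_vol}]
Suppose that the flows are not constant roof suspensions. By the proposition, the unstable Jacobians of corresponding periodic orbits agree. For volume preserving flows the stable multipliers are their reciprocals, so these agree too. Now (A6) shows that $h$ and $h^{-1}$ are $C^\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_diffeo}]
Suspend $f_i$ with the roof $c+\log\Jac f_i$, where $c$ is large. By the Livshits theorem the two suspensions are conjugate by a map of the form $(x,t)\mapsto(h(x),t+\omega(x))$.

Suppose that they are constant roof suspensions over some cross-sections. Then periods are given by evaluating a class in $H^1(M_1;\R)$. By the Franks--Newhouse theorem~\cite{N}, $f_1$ is conjugate to a hyperbolic toral automorphism, so $H^1(M_1;\R)$ is spanned by the class of the original fibration. Hence flow periods are proportional to $f_1$-periods, and $\log\Jac f_1$ is cohomologous to a constant. This constant is zero, because $\int\Jac f_1^n$ does not depend on $n$. That contradicts the hypothesis.

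So Proposition~\ref{prop_u} applies, and the unstable Jacobians match. Since the full Jacobians match, so do the stable multipliers. By (A6) the conjugacy of the flows is a $C^\infty$ diffeomorphism. Projecting along orbits, we see that $h$ is one too.
\end{proof}

The main step towards the proposition is the following statement about the maximal rank $m$ defined in Section~2.2.

\begin{lemma}\label{lem_rank}
If $\phi^t$ is not a constant roof suspension, then $m=d$.
\end{lemma}

We first derive the proposition, and then devote the rest of the section to the lemma.

\begin{proof}[Proof of Proposition~\ref{prop_u}]
Take $p$ and $y_1,\dots,y_d$ as in Lemma~\ref{lem_per}. Put $\mathbf Q^1=(Q^1_{y_j})_{j\le d}$ and $\mathbf Q^2=(Q^2_{h(y_j)})_{j\le d}$. By~\eqref{eq_DQ}, $\mathbf Q^1$ is a $C^\infty$ local diffeomorphism at $p$. By~\eqref{eq_matchQ}, $h^{-1}=(\mathbf Q^1)^{-1}\circ\mathbf Q^2$ near $h(p)$ in $W^u_2(h(p))$. Such points $h(p)$ are dense. So Lemma~\ref{lem_uniform} shows that $h^{-1}$ is uniformly smooth along $W^{0u}_2$.

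Let $J\ge0$ be the Jacobian of $h^{-1}$ along unstable leaves. It is continuous on $M_2$, and
$$
J(\phi_2^tx)\,J^u\phi_2^t(x)=J^u\phi_1^t(h^{-1}x)\,J(x).
$$
By Sard's theorem the open set $\{J>0\}$ is not empty. The unstable Jacobians match on every periodic orbit which meets this set. Given an arbitrary periodic orbit $\gamma$, specification provides a periodic orbit which follows $\gamma$ for $n$ periods and visits $\{J>0\}$, using a bounded amount of extra time. Letting $n\to\infty$ and using bounded distortion, we see that the Jacobians match on $\gamma$ too.

By the Livshits theorem, the displayed equation has a positive continuous solution $J_0$. The function $J/J_0$ is continuous and invariant, hence constant. So $J>0$ everywhere, and the inverse function theorem finishes the proof.
\end{proof}

\subsection{Null paths}

We begin the proof of Lemma~\ref{lem_rank}. A continuous path in an unstable leaf is {\it null} if every temporal distance $\rho_{x,y}$ is locally constant along it, wherever defined. By~\eqref{eq_P1}--\eqref{eq_P3}, the maps $\phi^t$ and $H_{x,y}$ send null paths to null paths.

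The same is true of $\eta^s$. Indeed, let $x'$ be joined to $x$ by a null path which lies in the domain of $\rho_{x,\eta^{s'}x}$ for all $s'$ between $0$ and $s$. All these functions vanish at $x'$. So the stable arc from $x'$ to $\Hol_{x,\eta^sx}(x')$ is obtained from the arc from $x$ to $\eta^sx$ by sliding along strong unstable leaves. By (A4),
\begin{equation}\label{eq_eta}
\eta^sx'=\Hol_{x,\eta^sx}(x')=H_{x,\eta^sx}(x').
\end{equation}

Fix $p$ and $y_1,\dots,y_m$ as in Lemma~\ref{lem_per}, and put $u=(Q_{y_1},\dots,Q_{y_m})$. By Proposition~\ref{prop_Q}(2) we have $u(p)=0$, and by~\eqref{eq_DQ} the map $u$ is a submersion at $p$. Complete it to smooth coordinates $(u,w)\in\R^m\times\R^{d-m}$ centered at $p$. Choose their domain $B_0\subset B$ to be a product of open balls.

\begin{claim}\label{cl_null}
If $z,z'\in B_0$ and $\rho_{p,y}(z)=\rho_{p,y}(z')$ for all $y\in W^s(p)$ near $p$, then $u(z)=u(z')$. A path in $B_0$ is null if and only if $u$ is constant on it.
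\end{claim}

\begin{proof}
Recall that $L^n\rho_{p,y}=\rho_{p,\phi^{nT}y}$. Under the first hypothesis, the slow sequence $L^nQ_{y_j}(z)-L^nQ_{y_j}(z')$ is $o(\nu^n)$, so it vanishes. This proves the first assertion, and shows that $u$ is constant on null paths.

For the converse, let $z\in B_0$ be good and let $v\in E^u(z)$ be annihilated by $\cD(z)$. By~\eqref{eq_P3}, $D(L^n\rho_{p,y_j})(z)v=0$ for all $n$. By Proposition~\ref{prop_Q}(3), the slow sequence $D(L^nQ_{y_j})(z)v$ is $o(\nu^n)$. Hence $DQ_{y_j}(z)v=0$. It follows that the $m$ independent covectors $DQ_{y_j}(z)$ lie in $\cD(z)$. By maximality of $m$ they span it.

Using~\eqref{eq_P3} again, we see that every temporal distance defined on an open subset of $B_0$ satisfies $\partial_w\rho_{x,y}=0$ at all good points, and so almost everywhere. It is continuous and locally in $W^{1,1}$, so it is locally independent of $w$.
\end{proof}

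We now assume that $m<d$ and reach a contradiction in each of two cases.

\subsection{Case I: rank zero}

Suppose that $m=0$. By Claim~\ref{cl_null}, every path in $B_0$ is null. Every weak stable leaf meets $B_0$. So each point of $M$ has an unstable neighborhood which is carried into $B_0$ by a map $\phi^t\circ H_{x,y}$. Hence all paths in unstable leaves are null, and all temporal distances vanish. By (A1) the flow is a constant roof suspension, contrary to our assumption.

\subsection{Case II: intermediate rank}\label{sec_caseII}

Suppose that $0<m<d$. We will use recurrence of null paths to show that temporal distances look the same at all points of $M$. This homogeneity will force an expansion rate at $p$ which a good point cannot have.

\begin{claim}\label{cl_const}
A continuous function on $M$ which is constant along null paths is constant.
\end{claim}

\begin{proof}
Let $\cA$ be the space of such functions. It is invariant under composition with $\phi^t$ and with $\eta^s$.

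Since $m<d$, there is a non-constant null path. Its forward images have arbitrarily large $d^u$-diameter, so they contain arbitrarily many points which are $1$-separated for $d^u$. By compactness of $M$ there are points $x_n,x_n'$, joined by null paths, such that $d^u(x_n,x_n')\ge1$ and $\dist(x_n,x_n')\to0$. By the local product structure,
$$
x_n'=\phi^{t_n}\eta^{s_n}z_n,\qquad z_n\in W^u_{loc}(x_n),\qquad t_n,\ s_n,\ d^u(x_n,z_n)\to0 .
$$
For large $n$ we have $s_n\ne0$. Otherwise $z_n$ and $\phi^{t_n}z_n$ would be backward asymptotic. As $t_n$ is small, this would force $t_n=0$ and $x_n'=z_n$, contradicting $d^u(x_n,x_n')\ge1$.

Define $T_n\to+\infty$ by $e^{\beta T_n}|s_n|=1$. Pass to a subsequence along which $s_n$ has constant sign and $\phi^{-T_n}x_n$ converges to a point $x$. Then
$$
\phi^{-T_n}x_n'=\phi^{t_n}\eta^{\pm1}\phi^{-T_n}z_n\longrightarrow\eta^{\pm1}x .
$$
Hence $F(x)=F(\eta^{\pm1}x)$ for all $F\in\cA$. Applying this to $F\circ\eta^s$, we get $F=F\circ\eta^1$ on the dense leaf $W^s(x)$, and so on $M$. Applying that identity to $F\circ\phi^t$, we get $F=F\circ\eta^s$ for all $s>0$. So $F$ is constant.
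\end{proof}

For $R>0$ and $z\in W^u(x)$ near $x$, define $\Theta_x(z)\in C([-R,R])$ by
$$
\Theta_x(z)(s)=\rho_{x,\eta^sx}(z).
$$
The map $\Theta_x(z)$ is jointly continuous in $x$ and $z$, and $\Theta_x(x)=0$.

\begin{claim}\label{cl_homog}
Let $R$ be sufficiently large. For every $x\in M$ and every small neighborhood $U$ of $p$ in $B_0$, we have $\Theta_x(z)\in\Theta_p(U)$ for all $z\in W^u(x)$ close enough to $x$.
\end{claim}

\begin{proof}
Let $B_1\subset B_0$ be a compact neighborhood of $p$. Let $\Xi$ be the compact set of triples $(x,s,t)$ such that $|s|\le R-1$, $|t|\le1$ and $\phi^t\eta^sx\in B_1$. Since $W^s$ is minimal, for large $R$ every $x\in M$ occurs in such a triple. Each triple gives a local homeomorphism $\chi=\phi^t\circ H_{x,\eta^sx}$ from $W^u_{loc}(x)$ into $B_0$. These maps and their inverses preserve null paths, are defined on balls of uniform size, and depend continuously on the triple.

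Fix a small $\delta>0$. For $z\in W^u_\delta(x)$ put
$$
z'=\chi^{-1}\big(u(\chi z),\,w(\chi x)\big).
$$
By Claim~\ref{cl_null}, the segment from $\chi z$ to $\chi z'$ is null. If $\delta$ is small, its preimage under $\chi$ lies in the domain of $\Theta_x$. Hence $\Theta_x(z')=\Theta_x(z)$.

Suppose that $\Theta_x(z)=0$. By~\eqref{eq_P1} and~\eqref{eq_P2}, $\rho_{\chi x,y}(\chi z)=0$ for all $y\in W^s(\chi x)$ near $\chi x$. By~\eqref{eq_P3}, $\rho_{p,y}(\chi z)=\rho_{p,y}(\chi x)$ for all $y\in W^s(p)$ near $p$. Claim~\ref{cl_null} gives $u(\chi z)=u(\chi x)$, that is, $z'=x$. Since $z'$ depends continuously on $(x,s,t,z)$, compactness gives the following statement about the sets $Z_x=\Theta_x(W^u_\delta(x))$.
\begin{itemize}
\item[$(*)$] For every $\delta'>0$ there is $\eps>0$ such that, for all $x$, every element of $Z_x$ of norm at most $\eps$ belongs to $\Theta_x(W^u_{\delta'}(x))$.
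\end{itemize}

Take $\eps$ corresponding to $\delta'=\delta/2$. Let $x$ and $x'$ be joined by a null path of diameter less than $\delta/2$. By~\eqref{eq_eta} and~\eqref{eq_P3}, the maps $\Theta_x$ and $\Theta_{x'}$ agree on $W^u_\delta(x)\cap W^u_\delta(x')$. By $(*)$, the sets $Z_x$ and $Z_{x'}$ then have the same intersection with the closed $\eps$-ball. Consequently, for each $g\in C([-R,R])$ with $\|g\|_0\le\eps/2$, the function
$$
x\mapsto\min\big(\eps/2,\ \dist(g,Z_x)\big)
$$
is constant along null paths. It is continuous, because the compact sets $Z_x$ vary continuously in the Hausdorff metric. By Claim~\ref{cl_const} it is constant.

Thus the intersection of $Z_x$ with the closed $\eps/2$-ball does not depend on $x$. For $z$ near $x$, the function $\Theta_x(z)$ is therefore a small element of $Z_p$. It remains to apply $(*)$ at $p$.
\end{proof}

We can now finish the proof of Lemma~\ref{lem_rank}. For $v\in E^u(p)$ put
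$$
g_v(s)=D\rho_{p,\eta^sp}(p)v,\qquad s\in\R .
$$
These continuous functions vanish at $s=0$ and form a vector space $V$ of dimension $m$. By~\eqref{eq_DQ}, the kernel of $v\mapsto g_v$ is the $w$-subspace. Let $R$ be large enough for Claim~\ref{cl_homog}, and so large that restriction to $[-R,R]$ is injective on $V$. By the uniformity in Lemma~\ref{lem_reg}(2), the map $\Theta_p$ is differentiable at $p$, with derivative $v\mapsto g_v|_{[-R,R]}$. Near $p$ it does not depend on $w$.

Fix $s_0\in\R$ and $v\in E^u(p)$. Put $x=\eta^{s_0}p$ and $g=g_v(s_0+\cdot)-g_v(s_0)$. Regard $rv$, for small $r>0$, as a point of $B_0$ by means of the coordinates. By~\eqref{eq_P2},
$$
\Theta_x(H_{p,x}(rv))=rg+o(r)\quad\text{in }C([-R,R]).
$$
By Claim~\ref{cl_homog}, the left side equals $\Theta_p(u_r,0)=g_{(u_r,0)}+o(|u_r|)$ for some $u_r\to0$. The linear map $u\mapsto g_{(u,0)}|_{[-R,R]}$ is injective, so $|u_r|=O(r)$. Dividing by $r$, we find that $g$ agrees on $[-R,R]$ with an element of $V$. This element is unique, so it is the same for all large $R$. Hence $g\in V$.

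We have shown that the finite-dimensional space $V\oplus\R$ is translation invariant. It is then invariant under convolution with smooth bump functions. Convolution with a sufficiently concentrated bump of integral one is close to the identity on this space, and so is surjective. Hence all elements of $V$ are smooth. In particular, $|g_v(s)|\le C\|v\|\,|s|$ for $|s|\le1$. Now~\eqref{eq_P1} and (A4) give, for each $s$ and all large $n$,
$$
|g_v(s)|=\big|g_{D\phi^{nT}v}(e^{-\beta nT}s)\big|\le Ce^{(a-\beta)nT}\|v\|\,|s| .
$$
Since $a<\beta_0\le\beta$, the right side tends to $0$. Thus $V=0$, contradicting $m>0$. This proves Lemma~\ref{lem_rank}.\qed

\section{Proof of Theorem~\ref{thm_main} on rigidity of general codimension one flows}

We may assume that the flows are not constant roof suspensions. Proposition~\ref{prop_u} then gives the last assertion of the theorem. For a periodic point $p=\phi_1^T(p)$ write $\lambda_1=J^s\phi_1^T(p)$ and $\lambda_2=J^s\phi_2^T(h(p))$. The remaining ingredient is the following lemma.

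\begin{lemma}\label{lem_stable}
If $\lambda_2<\lambda_1$ at $p$, then the restriction of $E^s_1$ to $W^u_1(p)$ is $C^\infty$ near $p$.
\end{lemma}

Let us deduce the theorem. If $\lambda_1=\lambda_2$ at all periodic points, then $h$ is a $C^\infty$ diffeomorphism by (A6). So assume that they differ at some periodic point.

We claim that $\lambda_2<\lambda_1$ at some periodic point. Let $\psi_1$ and $\psi_2$ be the stable potentials from (A5), the second one pulled back by $h$. If the claim failed, we would have $\int\psi_1\le\int\psi_2$ for all periodic measures. The same would then hold for all invariant measures, in which periodic measures are dense. Both potentials have zero pressure, so the equilibrium state of $\psi_1$ would also be the equilibrium state of $\psi_2$. The potentials would then be cohomologous, and all multipliers would agree. This proves the claim.

By specification and bounded distortion, periodic points with $\lambda_2<\lambda_1$ are then dense. Regard $E^s_1$ as a H\"older map from $M_1$ to the projectivized tangent bundle. It is equivariant for the flow induced by $D\phi_1^t$. By Lemmas~\ref{lem_stable} and~\ref{lem_uniform} it is uniformly smooth along $W^u_1$. It is also uniformly smooth along $W_1^{0s}$, so it is $C^\infty$ by (A6). Exchanging the roles of the flows shows that $E^s_2$ is $C^\infty$. This proves Theorem~\ref{thm_main}, given the lemma.

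\begin{proof}[Proof of Lemma~\ref{lem_stable}]
The idea is that $h$ has a transverse derivative along $W^u_1(p)$ which is smooth and which annihilates $E^s_1$.

Replace $T$ by a large multiple. Choose smooth coordinates $(z,t,s)\in\R^d\times\R\times\R$ centered at $p$, in which $X_1=\partial_t$ and $W^u_{1,loc}(p)=\{t=s=0\}$. Near the origin,
$$
\phi_1^{-T}(z,t,s)=\big(F(z,s),\ t+r(z,s),\ s\,c(z,s)\big),
$$
where $F,r,c$ are smooth, $r(z,0)=0$ and $c\ne0$. On a small closed ball $B\subset\R^d$ centered at $0$, the map $f=F(\cdot,0)$ satisfies $\|Df\|\le\frac14$.

Pick $y\ne p$ in $W^s_{1,loc}(p)$ and put $y_n=\phi_1^{nT}y$. We consider only large $n$. The weak unstable plaque through $y_n$ is a graph $\{s=s_n(z)\}$. Since $W^{0u}_1$ is $C^1$, we have $C^{-1}\lambda_1^n\le|s_n|\le C\lambda_1^n$ on $B$. By (A2), $s_n\to0$ in every $C^k$. Put
$$
f_n(z)=F(z,s_{n+1}(z)),\qquad r_n(z)=r(z,s_{n+1}(z)).
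$$
Then $f_n(B)\subset B$ and $\|Df_n\|\le\frac12$. Invariance of $W_1^{0u}$ gives
$$
s_{n+1}=c(\cdot,s_{n+1})^{-1}\cdot(s_n\circ f_n).
$$
By Lemma~\ref{lem_linear}, the functions $\sigma_n=\lambda_1^{-n}s_n$ are bounded in every $C^k$. Hence $f_n-f$ and $r_n$ are $O(\lambda_1^n)$ in every $C^k$.

Using a chart at $h(p)$, define
$$
h_n(z)=h(z,0,s_n(z)),\qquad h_\infty(z)=h(z,0,0),\qquad\zeta_n=\lambda_1^{-n}(h_n-h_\infty).
$$
By Proposition~\ref{prop_u}, the maps $h_n$ are bounded in every $C^k$.

We first compute $\zeta_n$ up to a small error. At the point $(z,0,0)$ write $\partial_s=v^s(z)+v^{0u}(z)$, with $v^s\in E^s_1$ and $v^{0u}\in E^{0u}_1$. The point $\bar z_n=\Hol_{p,y_n}(z,0,0)$ lies on the stable curve through $(z,0,0)$, at distance $O(\lambda_1^n)$. It also lies on the graph of $s_n$, so its $s$-coordinate is $s_n(z)+o(\lambda_1^n)$. The $s$-component of $v^s$ is $1$. Therefore $\bar z_n=(z,0,0)+s_n(z)v^s(z)+o(\lambda_1^n)$, that is,
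$$
(z,0,s_n(z))-\bar z_n=s_n(z)v^{0u}(z)+o(\lambda_1^n).
$$
The two points on the left lie in one weak unstable plaque, and the derivative $Dh$ along $W_1^{0u}$ is continuous. Hence
$$
h_n(z)-h(\bar z_n)=s_n(z)Dh(v^{0u}(z))+o(\lambda_1^n).
$$
On the other hand, $h(\bar z_n)=\Hol_{h(p),h(y_n)}(h_\infty(z))$. Since $W_2^{0u}$ is $C^1$, this point is within $O(\lambda_2^n)=o(\lambda_1^n)$ of $h_\infty(z)$. We conclude that, uniformly on $B$,
\begin{equation}\label{eq_zeta}
\zeta_n=\sigma_n\,Dh(v^{0u})+o(1).
\end{equation}
In particular, the $\zeta_n$ are bounded in $C^0$.

Next we bound their derivatives. Put $\Phi(\xi,t)=\phi_2^{T+t}(\xi)$. The conjugacy equation gives
$$
h_{n+1}=\Phi(h_n\circ f_n,\,r_n),\qquad h_\infty=\Phi(h_\infty\circ f,\,0).
$$
Subtract these equations, apply the integral form of the mean value theorem to $\Phi$, and write
$$
h_n\circ f_n-h_\infty\circ f=\lambda_1^n\,\zeta_n\circ f_n+(h_\infty\circ f_n-h_\infty\circ f).
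$$
The last bracket and $r_n$ are $O(\lambda_1^n)$ in every $C^k$. We obtain $\zeta_{n+1}=P_n\cdot(\zeta_n\circ f_n)+R_n$, where $P_n$ and $R_n$ are bounded in every $C^k$. By Lemma~\ref{lem_linear}, so are the $\zeta_n$.

The functions $|\sigma_n|$ are bounded away from zero. Hence the maps $\zeta_n/\sigma_n$ are bounded in every $C^k$. By~\eqref{eq_zeta} they converge uniformly to $Dh(v^{0u})$, which is therefore $C^\infty$ on $B$. Since $Dh|_{E^{0u}_1}$ is injective and is smooth along $W^u_1(p)$, the field $v^{0u}$ is $C^\infty$. So is the field $v^s=\partial_s-v^{0u}$, which spans $E^s_1$.
\end{proof}

\section{Proof of Theorem~\ref{thm_sharp} on the exceptional flows}

\subsection{Failure of rigidity}

Fix a periodic orbit $\gamma$. Only finitely many orbits have the same period as $\gamma$, and a $C^1$ conjugacy preserves periods and multipliers. So it suffices to find conjugate flows, arbitrarily close to $\phi^t$, for which $\gamma$ keeps its period and changes its stable multiplier.

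For a constant roof suspension, we perturb the base diffeomorphism so as to keep the orbit and change this multiplier, and we keep the roof. Structural stability provides the conjugacy.

Now suppose that $E^s$ is $C^\infty$. Let $S$ be a smooth non-vanishing section of $E^s$ near a point $p\in\gamma$. Choose a smooth function $g$, supported near $p$, such that $g=0$ and $Sg\ge0$ on $\gamma$, and $Sg(p)>0$. For small $\eps>0$, let $\psi^t$ be the Anosov flow generated by $X+\eps gS$. It has $\gamma$ as an orbit with the same period, and the stable multiplier is multiplied by $\exp(\eps\int_\gamma Sg)\ne1$.

The flow $\psi^t$ preserves the smooth foliation $W^s$ and contracts its leaves exponentially. On local leaf spaces it induces the same flow as $\phi^t$. So $d^s(\psi^tx,\phi^tx)\le C\eps$ for $|t|\le1$. It follows that $\psi^t\circ\phi^{-t}$ converges uniformly as $t\to+\infty$. The limit $h$ satisfies $h\circ\phi^t=\psi^t\circ h$ and moves points a bounded distance along $W^s$. In the same way $\phi^t\circ\psi^{-t}$ converges to a map $h'$. The map $h'\circ h$ commutes with $\phi^t$ and moves points a bounded distance along contracted leaves, so it is the identity. Likewise $h\circ h'$ is the identity. Thus $h$ is a conjugacy, which proves part (1).

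\subsection{A non-suspension flow with smooth stable distribution}

We take the following data from~\cite[Corollary~1.3 and Section~4.1]{FMP}. There are a closed hyperbolic 3-manifold $\Gamma\backslash\mathbb H^3$, an action of $\Gamma$ on $S^1$ by homeomorphisms, and a continuous equivariant map $\ell\colon S^1\to S^2=\partial\mathbb H^3$ (a Cannon--Thurston map) with two properties. Lebesgue almost every point of $S^2$ has exactly one preimage. The resulting measure $\omega(A)=\operatorname{Leb}(\ell(A))$ on $S^1$ has full support and no atoms.

Let $\langle\cdot,\cdot\rangle$ be the form of signature $(+,-,-,-)$ on $\R^4$. Let $\mathbb H^3$ be the upper sheet of $\{\langle x,x\rangle=1\}$, and let $\cC$ be the future light cone without its vertex. Identify $S^2$ with $\cC\cap\{x_0=1\}$. Put
$$
\Omega=\{(w,\theta)\in\cC\times S^1:\langle w,\ell(\theta)\rangle>0\},\qquad\phi^t(w,\theta)=(e^tw,\theta).
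$$
The formulas
$$
x=\frac w2+\frac{\ell(\theta)}{\langle w,\ell(\theta)\rangle},\qquad w=2x-\frac{\ell(\theta)}{\langle x,\ell(\theta)\rangle}
$$
give a $\Gamma$-equivariant homeomorphism between $\Omega$ and $\mathbb H^3\times S^1$. So $M=\Gamma\backslash\Omega$ is a closed topological 4-manifold, and $\phi^t$ descends to it. Up to the direction of time, this is the topological flow of~\cite{FMP}.

The visual measure from $x\in\mathbb H^3$ has density $\langle x,\xi\rangle^{-2}$ at $\xi\in S^2$, and the family of visual measures is equivariant. By homogeneity and continuity, the same formula gives an equivariant family for $x\in\cC$. Hence the measures $d\omega_w=\langle w,\ell(\theta)\rangle^{-2}d\omega(\theta)$ satisfy $\gamma_*\omega_w=\omega_{\gamma w}$ for $\gamma\in\Gamma$. Near each point $(w_0,\theta_0)\in\Omega$ we use the chart
$$
(w,\theta)\mapsto(w,s),\qquad s=\int_{\theta_0}^\theta d\omega_w .
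$$
It is a local homeomorphism, because $\omega$ has full support and no atoms. Changes of charts, and elements of $\Gamma$, have the form $(w,s)\mapsto(\gamma w,\pm s+c(w))$. Here $\pm c(w)$ is the integral of $\langle w,\ell(\theta)\rangle^{-2}$ against $\omega$ over a fixed arc on which $\langle w,\ell(\theta)\rangle$ is bounded away from zero. So $c$ is $C^\infty$, and we have defined a smooth structure on $M$.

In these charts $\phi^t(w,s)=(e^tw,e^{-2t}s)$, so the flow is smooth. The Lorentz invariant volume on $\cC$ is multiplied by $e^{2t}$ under $w\mapsto e^tw$. Its product with $|ds|$ is therefore a smooth invariant volume on $M$.

The smooth line field $E^s=\R\partial_s$ is contracted by the factor $e^{-2t}$. The quadratic form $-\langle dw,dw\rangle$ is well defined on $M$ and is positive semidefinite, with kernel $E^s\oplus\R X$. The flow multiplies it by $e^{2t}$. So the invariant bundle $E^s\oplus\R X$ is not expanded, while the quotient of $TM$ by it is expanded by $e^t$. The graph transform is then a contraction on the space of continuous complements to $E^s\oplus\R X$. Its fixed point is a uniformly expanded invariant bundle $E^u$. Thus $\phi^t$ is a codimension one Anosov flow with $C^\infty$ stable distribution.

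Finally, $\pi_1(M)$ maps onto $\Gamma$, so it is not solvable. By the Franks--Newhouse theorem~\cite{N}, $\phi^t$ is not a suspension. This proves part (2).\qed

\begin{thebibliography}{GRH4}

\bibitem[B]{B} R. Bowen, {\it Periodic orbits for hyperbolic flows}, Amer. J. Math. 94 (1972).

\bibitem[BR]{BR} R. Bowen, D. Ruelle, {\it The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975).

\bibitem[dlL]{dlL} R. de la Llave, {\it Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. 150 (1992).

\bibitem[FO]{FO} J. Feldman, D. Ornstein, {\it Semirigidity of horocycle flows over compact surfaces of variable negative curvature}, Ergodic Theory Dynam. Systems 7 (1987).

\bibitem[FMP]{FMP} S. Fenley, K. Mann, R. Potrie, {\it Exotic codimension one Anosov flows}, arXiv:2605.25082.

\bibitem[Gh]{Gh} \'E. Ghys, {\it Codimension one Anosov flows and suspensions}, Lecture Notes in Math. 1331, Springer, 1988.

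\bibitem[GLRH]{GLRH} A. Gogolev, M. Leguil, F. Rodriguez Hertz, {\it Smooth rigidity for 3-dimensional dissipative Anosov flows}, arXiv:2510.23872.

\bibitem[GRH1]{GRH1} A. Gogolev, F. Rodriguez Hertz, {\it Smooth rigidity for codimension one Anosov flows}, Proc. Amer. Math. Soc. 151 (2023); arXiv:2112.01595.

\bibitem[GRH2]{GRH2} A. Gogolev, F. Rodriguez Hertz, {\it Smooth rigidity for 3-dimensional volume preserving Anosov flows and weighted marked length spectrum rigidity}, arXiv:2210.02295.

\bibitem[GRH3]{GRH3} A. Gogolev, F. Rodriguez Hertz, {\it Smooth rigidity for very non-algebraic Anosov diffeomorphisms of codimension one}, 2021; theorem numbering as quoted in~\cite{GRH1}.

\bibitem[GRH4]{GRH4} A. Gogolev, F. Rodriguez Hertz, {\it Symplecto-rigidity and bootstrap for Anosov symplectomorphisms and contact Anosov flows}, arXiv:2609.10769.

\bibitem[GBL]{GBL} Y. Guedes Bonthonneau, T. Lefeuvre, {\it Radial source estimates in H\"older--Zygmund spaces for hyperbolic dynamics}, arXiv:2011.06403.

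\bibitem[Ham]{Ham} U. Hamenst\"adt, {\it Regularity of time-preserving conjugacies for contact Anosov flows with $C^1$-Anosov splitting}, Ergodic Theory Dynam. Systems 13 (1993).

\bibitem[Has]{Hass} B. Hasselblatt, {\it Regularity of the Anosov splitting and of horospheric foliations}, Ergodic Theory Dynam. Systems 14 (1994).

\bibitem[He]{He} H. Hennion, {\it Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens}, Proc. Amer. Math. Soc. 118 (1993).

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, {\it Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[Ho]{Ho} L. H\"ormander, {\it The boundary problems of physical geodesy}, Arch. Rational Mech. Anal. 62 (1976).

\bibitem[J]{J} J.-L. Journ\'e, {\it A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem[KH]{KH} A. Katok, B. Hasselblatt, {\it Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

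\bibitem[M]{Mar} G. Margulis, {\it Certain measures associated with U-flows on compact manifolds}, Funct. Anal. Appl. 4 (1970).

\bibitem[N]{N} S. Newhouse, {\it On codimension one Anosov diffeomorphisms}, Amer. J. Math. 92 (1970).

\bibitem[Pl]{Pl} J. Plante, {\it Anosov flows}, Amer. J. Math. 94 (1972).

\bibitem[TZ]{TZ} M. Tsujii, Z. Zhang, {\it Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. 197 (2023).

\bibitem[V]{V} A. Verjovsky, {\it Codimension one Anosov flows}, Bol. Soc. Mat. Mexicana 19 (1974).

\end{thebibliography}

\end{document}
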